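# Rationality of limiting eta invariants in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheeger and Gromov conjectured that the limiting eta invariant of a manifold collapsing with bounded covering geometry is rational. They made the same conjecture for the integral of the Hirzebruch $L$-form over a complete manifold of finite volume with bounded covering geometry. Rong proved these statements in dimensions three and four, respectively. We prove both in every dimension when the fundamental group is residually finite and has bounded torsion. This includes all finitely generated subgroups of $GL_n(\mathbb C)$.

## 1. Introduction

Gornet and Richardson [GR] computed the eta invariant of the Dirac operator on Heisenberg three-manifolds. Their answer is a local term, proportional to the volume, plus a rational number. They also found that their spectral method does not extend to general nilmanifolds.

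How general is the form "local term plus rational number"? Manifolds that collapse with bounded curvature are assembled from nilmanifolds. For the signature operator on these manifolds, the question goes back to work of Cheeger and Gromov from 1985.

Throughout, manifolds are oriented and $\eta$ is the eta invariant of the signature operator. A complete metric has *bounded covering geometry* if $|\sec|\le1$ and the universal cover has injectivity radius at least $1$. Cheeger and Gromov [CG1, CG2] showed that the following two quantities exist and are independent of the metrics used. They conjectured that both are rational; see [R3, §1d].

**Conjecture 1.** If a closed manifold $N^{4k-1}$ has metrics $g_i$ with bounded covering geometry and $\operatorname{vol}(g_i)\to0$, then $\lim\eta(N,g_i)\in\mathbb Q$.

**Conjecture 2.** If a complete manifold $M^{4k}$ has finite volume and bounded covering geometry, then $\int_ML\in\mathbb Q$.

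### Previous results

Rong proved Conjecture 1 in dimension three [R1] and Conjecture 2 in dimension four [R2]. He used three-manifold topology to find local torus actions with $\pi_1$-injective orbits. Cheeger and Rong [CR] found such actions in all dimensions when the diameters stay bounded and the fundamental group has bounded torsion.

There are also explicit formulas for particular fibrations: Heisenberg manifolds [DS], torus bundles [ADS, BC], circle bundles [Z] and Seifert fibrations [Go]. I know of no earlier result for general collapse in higher dimensions.

### New results

A group has *bounded torsion* if the orders of its elements of finite order are bounded.

**Theorem A.** *Conjecture 1 holds in every dimension if $\pi_1N$ is residually finite and has bounded torsion.*

**Theorem B.** *Conjecture 2 holds in every dimension if $\pi_1M$ is residually finite and has bounded torsion.*

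Theorem A needs no diameter bound, and Theorem B does not assume finite topological type. By the theorems of Malcev and Selberg, the hypothesis holds for every finitely generated subgroup of $GL_n(\mathbb C)$.

Theorem A follows from a statement about arbitrary metrics. Given a homomorphism from $\pi_1N$ to a countable group $\pi$, let $\eta_{(2)}$ be the von Neumann eta invariant of the associated cover. The difference $\rho(N)=\eta-\eta_{(2)}$ is independent of the metric [CG1].

**Theorem C.** *Let $N^{4k-1}$ be closed and let $\pi$ be residually finite. Suppose $N$ has a nilpotent structure in which the fundamental group of every orbit has infinite image in $\pi$. Then for every metric $g$,*
$$\eta(N,g)-\eta_{(2)}(N,g)\in\mathbb Q.$$

The orbits may be singular, may vary in dimension, and need not be $\pi_1$-injective. When the cover is homogeneous, $\eta_{(2)}$ is proportional to the volume, and we obtain a formula of the shape found in [GR].

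The conjectures for arbitrary fundamental groups are not settled here. Bounded torsion is used only to show that short geodesic loops have infinite order. Residual finiteness is used only in Lemma 5.1.

### Method

We express the invariant as an $L^2$-signature and cut the manifold into pieces whose fundamental groups have abelian image. We then cut their character tori into rational polytopes. The $L^2$-signature becomes the integral of an ordinary Chern character form over a closed current built from these polytopes. This current represents a rational homology class.

Several ingredients are borrowed. The use of acyclic groups is due to Chang and Weinberger [CW]. Lemma 3.2 is in the spirit of Brumfiel [Br]. The current is of Ruelle–Sullivan type [RS], and we study it with Sullivan's polynomial forms [Su].

## 2. Results we quote

**(Q1) $L^2$-signatures** [Ram, LS, CW; COT, §5]. Let $\mathcal N\pi$ be the group von Neumann algebra and $\mathcal U\pi$ its algebra of affiliated operators. For a compact manifold $W^{4k}$ mapping to $B\pi$, let $\operatorname{sign}_{(2)}W$ be the von Neumann signature of the intersection form on $H_{2k}(W;\mathcal U\pi)$. Then
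$$\operatorname{sign}_{(2)}W-\operatorname{sign}W=\rho(\partial W).$$
These invariants do not change when $\pi$ is embedded in a larger group. Passing to the cover given by a finite-index subgroup multiplies $\operatorname{sign}_{(2)}$ by the index. The von Neumann signature defines a homomorphism $L_{4k}(\mathcal U\pi)\to\mathbb R$.

**(Q2) The Cheeger–Gromov estimates** [CG1, CG2, CG3]. Take $\pi$ to be the fundamental group. With bounded covering geometry, $|\eta_{(2)}(N,g)|\le C_k\operatorname{vol}(g)$. So the limit in Conjecture 1 equals $\rho(N)$. In Conjecture 2, $M$ has an exhaustion by compact domains $M_j$ with $\operatorname{sign}_{(2)}M_j\to\int_ML$.

**(Q3) Nilpotent structures.** We use the atlas formulation of [R4, §1.2]. Write $FX$ for the part of the oriented orthonormal frame bundle above a set $X$. A *nilpotent structure* on an $n$-manifold, $n\ge3$, consists of a locally finite open cover $\{U_\alpha\}$ and smooth fibre bundles $p_\alpha:FU_\alpha\to Y_\alpha$ with the following properties.

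- The fibres are compact nilmanifolds, possibly points. The structure group is affine, and $SO(n)$ permutes the fibres by affine maps.
- The set $F(U_\alpha\cap U_\beta)$ is a union of fibres of each of $p_\alpha$ and $p_\beta$. On it, one is an affine subfibration of the other.

Thus, in a larger fibre $\Gamma\backslash G$, the smaller fibres are the images of the cosets of a connected rational subgroup of $G$. This subgroup is normalized by $\Gamma$ and hence is normal.

The *orbit* through $x$ is the projection of the largest fibre through a frame at $x$. It is the quotient of that fibre by a free action of a compact Lie group. So the fundamental group of the fibre maps onto a finite-index subgroup of that of the orbit.

Cheeger, Fukaya and Gromov [CFG, Theorem 1.7 and Appendix 1] construct a nilpotent structure on every complete $n$-manifold with $|\sec|\le1$. There is $\delta(n)>0$ such that every $\delta$-ball lies in a tubular neighbourhood of some orbit, over which the fibration defining that orbit extends. In particular, *every loop at $x$ of length less than $\delta$ has a positive power freely homotopic into the orbit through $x$.*

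**(Q4) Algebraic $L$-theory** [Ran, LM]. For a complex $*$-algebra $A$, let $\mathbb L(A)$ be the projective symmetric $L$-theory spectrum. Nonunital homomorphisms are handled by unitalization, as in [LN]. This functor is $2$-periodic and Morita invariant, and commutes with finite products of unital algebras. The groups $L_0$ and $L_1$ are the Witt groups of Hermitian forms and formations.

Suppose algebras $A_J$ are indexed by the nonempty subsets of a finite set, with compatible maps $A_{J'}\to A_J$ for $J\subset J'$. An *$n$-dimensional Poincaré ad* consists of compatible symmetric complexes of dimension $n-|J|+1$ over the $A_J$. Each is Poincaré relative to the boundary induced from the larger subsets. Such an ad defines an element of $\pi_n\operatorname{hocolim}_J\mathbb L(A_J)$. If the $A_J$ map compatibly to $A$, the image of this element in $L_n(A)$ is the class of the glued complex.

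**(Q5) Comparison with $K$-theory** [LN, Theorems A and C]. On separable complex $C^*$-algebras, the spectrum-valued functors $\mathbb K[\frac12]$ and $\mathbb L[\frac12]$ are naturally equivalent. On $\pi_0$, a projection corresponds to the positive definite form on its image.

## 3. A rationality criterion

A *decomposition* of a compact triangulated $n$-manifold $W$ is a cover by subcomplexes $W_1,\dots,W_d$ forming a manifold ad. This means that each nonempty $W_J=\bigcap_{j\in J}W_j$ is a manifold of dimension $n-|J|+1$. Its boundary is the union of the codimension-zero pieces $W_J\cap\partial W$ and $W_{J\cup\{i\}}$, $i\notin J$. The sets $W_j\cap\partial W$ are required to decompose $\partial W$ in the same way.

A *stratum* is a component of some $W_J$. Let $\Sigma$ be the set of strata, ordered by inclusion.

**Proposition 3.1.** *Let $W^{4k}$ have a decomposition and a map to $B\pi$. Suppose that for every stratum $\sigma$:*

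*(a) the image $\Lambda_\sigma$ of $\pi_1\sigma$ in $\pi$ is abelian;*

*(b) there is a finite set $T_\sigma\subset\Lambda_\sigma$ of elements of infinite order such that*
$$H_*(\sigma\cap\partial W;\mathbb C_\chi)=0$$
*for every unitary character $\chi$ of $\Lambda_\sigma$ with $\chi(\gamma)\ne1$ for all $\gamma\in T_\sigma$.*

*Then $\operatorname{sign}_{(2)}W\in\mathbb Q$.*

The proof takes six steps.

### Step 1. A Fourier transform on each stratum

Let $V$ be the vertex set of $W$. Choose a lift $\tilde x$ of each vertex to the $\pi$-cover. Write $E_{xy}$ for the matrix units. On $M_V(\mathcal N\pi)$ use the trace $\operatorname{Tr}a=\sum_x\operatorname{tr}_\pi a_{xx}$.

Let $\sigma$ be a stratum with vertex set $V_\sigma$. Define $\mathcal G_\sigma$ to be the set of matrices $gE_{xy}$, with $x,y\in V_\sigma$ and $g\in\pi$, such that $\tilde x$ and $g\tilde y$ lie in the same component of the preimage of $\sigma$. This is a connected groupoid with vertex groups isomorphic to $\Lambda_\sigma$. If $\sigma\subset\tau$, then $\mathcal G_\sigma\subset\mathcal G_\tau$.

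Let $\mathbb T$ be the unit circle, and put $Z_\sigma=\operatorname{Hom}(\mathcal G_\sigma,\mathbb T)$. A choice of spanning tree gives
$$\mathbb C\mathcal G_\sigma\cong M_{V_\sigma}(\mathbb C\Lambda_\sigma),\qquad Z_\sigma\cong\widehat\Lambda_\sigma\times\mathbb T^{|V_\sigma|-1}.$$
For $\sigma\subset\tau$, restriction $Z_\tau\to Z_\sigma$ is surjective, because characters and spanning trees extend. It therefore preserves Haar probability measure $dz$.

For $a\in\mathbb C\mathcal G_\sigma$, define $\hat a:Z_\sigma\to M_{V_\sigma}(\mathbb C)$ by linearity from
$$\widehat{gE_{xy}}(z)=z(gE_{xy})E_{xy}.$$
The gauge group $\mathbb T^{V_\sigma}$ acts on $Z_\sigma$ by $(hz)(gE_{xy})=h_xz(gE_{xy})h_y^{-1}$, and $\hat a(hz)=h\hat a(z)h^{-1}$. An equivariant function is determined by its values on $\widehat\Lambda_\sigma\times\{1\}$. There $\hat a$ is the usual Fourier transform.

Hence all measurable equivariant functions define elements of $M_V(\mathcal U\pi)$. The bounded ones lie in $M_V(\mathcal N\pi)$ and satisfy
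$$\operatorname{Tr}a=\int_{Z_\sigma}\operatorname{tr}\hat a(z)\,dz.\tag{1}$$
For $\sigma\subset\tau$, the transform of $a$ on $Z_\tau$ is the pullback of its transform on $Z_\sigma$, padded with zeros. This exact compatibility is the reason for keeping the gauge factor $\mathbb T^{|V_\sigma|-1}$.

### Step 2. Cutting the character tori

For each $\sigma$, choose loops in $\mathcal G_\sigma$ representing $T_\sigma$ and a basis of a free abelian subgroup of finite index in $\Lambda_\sigma$. Let $S$ be the set of all these loops, and put $S_\sigma=S\cap\mathcal G_\sigma$. Define
$$Z_\sigma^\circ=\{z\in Z_\sigma:z(s)\ne1\text{ for all }s\in S_\sigma\}.$$
This set has full measure, since each $s$ has infinite order.

Let $\bar Z_\sigma\subset Z_\sigma\times\mathbb T^{S_\sigma}$ be the closure of the graph of $z\mapsto(\sqrt{z(s)})_s$ over $Z^\circ_\sigma$. We take the square roots with positive imaginary part. This is a compact semialgebraic set. Restriction gives compatible measure-preserving maps $\bar Z_\tau\to\bar Z_\sigma$.

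On a component $\mathbb R^l/\mathbb Z^l$ of $\widehat\Lambda_\sigma$, we can write $z(s)=e^{2\pi i\ell_s}$. Here $\ell_s$ is affine, with integral linear part and rational constant term. The linear parts span the dual of $\mathbb R^l$. So the nonempty regions $\{n_s<\ell_s<n_s+1\text{ for all }s\}$, with $n_s\in\mathbb Z$, are bounded open convex rational polytopes. Each embeds in the torus. Recording the square roots amounts to recording the numbers $\ell_s-n_s$, which separates their closures. Therefore
$$\bar Z_\sigma\cong P_\sigma\times\mathbb T^{|V_\sigma|-1},\qquad Z^\circ_\sigma\cong P^\circ_\sigma\times\mathbb T^{|V_\sigma|-1},$$
where $P_\sigma$ is a finite disjoint union of compact convex rational polytopes and $P_\sigma^\circ$ is its interior.

Identify $\mathbb T$ with $\mathbb R/\mathbb Z$. The measure $dz$ is then a rational multiple of Lebesgue measure. On each component, a restriction map has the form
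$$(p,t)\longmapsto(\phi(p),\ \psi(p)+Lt),\tag{2}$$
with $\phi,\psi$ rational affine and $L$ integral.

We use three algebras of gauge-equivariant functions with values in $M_{V_\sigma}(\mathbb C)$:

- $A_\sigma$ consists of the continuous functions on $\bar Z_\sigma$;
- $A_\sigma^{\rm sa}$ consists of the continuous semialgebraic functions on $\bar Z_\sigma$;
- $R_\sigma$ consists of the continuous semialgebraic functions on $Z_\sigma^\circ$, possibly unbounded.

All three are $*$-subalgebras of $M_V(\mathcal U\pi)$ that contain $\mathbb C\mathcal G_\sigma$ and increase with $\sigma$. We have $A_\sigma\supset A_\sigma^{\rm sa}\subset R_\sigma$. Let $D\subset M_V(\mathcal N\pi)$ be the separable unital $C^*$-algebra generated by all the $A_\sigma$.

### Step 3. The signature class

Consider the chain complex of $\sigma\cap\partial W$ over $\mathbb C\Lambda_\sigma$. By (b), its combinatorial Laplacian is invertible at every point of $P^\circ_\sigma$. By Cramer's rule, the inverse is continuous and semialgebraic. So, under the Morita equivalence of Step 1, this complex becomes contractible over $R_\sigma$.

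The relative chain complexes $C(\sigma,\sigma\cap\partial W)$ over $\mathbb C\mathcal G_\sigma$ carry compatible symmetric structures, given by the fundamental classes. Poincaré–Lefschetz duality and the contractibility just proved show that
$$C^{\dim\sigma-*}(\sigma,\partial\sigma)\longrightarrow C_*(\sigma)\longrightarrow C_*(\sigma,\sigma\cap\partial W)$$
are equivalences over $R_\sigma$.

These complexes therefore form a Poincaré ad over the algebras $\bigoplus_{\sigma\in\pi_0W_J}R_\sigma$. Each of these sums is a subalgebra of $M_V(\mathcal U\pi)$, because distinct components have disjoint vertex sets. By (Q4), after separating components, we obtain a class in
$$\pi_{4k}\operatorname{hocolim}_{\sigma\in\Sigma}\mathbb L(R_\sigma).\tag{3}$$
Its image in $L_{4k}(M_V(\mathcal U\pi))=L_{4k}(\mathcal U\pi)$ is the class of $C(W,\partial W;\mathcal U\pi)$. The signature of this class is $\operatorname{sign}_{(2)}W$.

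### Step 4. Passing to bounded operators

**Lemma 3.2.** *Let $X$ be a bounded, locally compact, contractible semialgebraic set. Let $\mathcal S(X)$ be the algebra of continuous semialgebraic complex functions on $X$. Then $\mathbb L(\mathbb C)\to\mathbb L(\mathcal S(X))$ is an equivalence.*

*Proof.* Let $f$ be a continuous semialgebraic map from $X$ to a compact semialgebraic set. We first show that $f$ is joined to a constant by a finite sequence of such maps, with consecutive terms as uniformly close as we wish.

Identify $X$ with the graph of $f$, and let $\bar X$ be its closure. Then $f$ extends continuously to $\bar X$. Triangulate $\bar X$ semialgebraically so that the closed set $\bar X\setminus X$ is a full subcomplex. The set $X$ retracts along straight segments onto the compact subcomplex spanned by the remaining vertices. Follow this retraction by a piecewise linear contraction of that subcomplex.

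The resulting semialgebraic contraction $r_t$ of $X$ is Lipschitz in $t$, uniformly on $X$, in the simplicial metric. The map $f$ is uniformly continuous in that metric. So the maps $f\circ r_{i/m}$ give the required sequence for large $m$.

A finitely generated projective $\mathcal S(X)$-module is the image of a self-adjoint projection, and uniformly close projections have isomorphic images. Hence all such modules are free. A nonsingular Hermitian form splits into its positive and negative spectral parts. Both parts are free, and Gram–Schmidt makes the form constant. Thus $L_0(\mathcal S(X))=\mathbb Z$.

A formation may now be taken in the constant form $H$ of signature $(n,n)$. Its Lagrangians are the graphs of semialgebraic maps $u,u':X\to U(n)$. In $L_1$ we have
$$[H;u,u']+[H;u',u'']=[H;u,u''],$$
and a pair of complementary Lagrangians represents zero. If $u$ and $u'$ are close, the graph of $-u$ is complementary to both, so $[H;u,u']=0$. The sequences constructed above and the connectedness of $U(n)$ give $L_1=0$. Periodicity completes the proof. ∎

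The algebras $A_\sigma^{\rm sa}$ and $R_\sigma$ are products of matrix algebras over $\mathcal S(P)$ and $\mathcal S(P^\circ)$, respectively, where $P$ runs over the components of $P_\sigma$. By the lemma, $\mathbb L(A_\sigma^{\rm sa})\to\mathbb L(R_\sigma)$ is an equivalence.

So the class (3) lifts to the diagram $A^{\rm sa}_\sigma$. Map the lift to the diagram $A_\sigma$ and apply periodicity and (Q5). All maps are compatible with the inclusions into $M_V(\mathcal U\pi)$. It therefore suffices to prove that
$$\pi_0\operatorname{hocolim}_{\Sigma}\mathbb K(A_\sigma)\longrightarrow K_0(D)\xrightarrow{\ \operatorname{Tr}\ }\mathbb R\tag{4}$$
takes rational values.

### Step 5. The trace as a Chern number

If necessary, add to $\Sigma$ one element, incomparable with the others and carrying the zero algebra. We may then assume $|\Sigma|=q+1$ with $q$ odd.

From now on, $J$ denotes a subset of $\Sigma$. If $J$ is a nonempty chain of strata, put $A_J=A_{\min J}$ and $\bar Z_J=\bar Z_{\min J}$. Otherwise put $A_J=0$, and let $\bar Z_J$ be a point. The $A_J$ form a cube of algebras. By the Bousfield–Kan formula, the homotopy colimit in (4) is $\operatorname{hocolim}_{J\ne\emptyset}\mathbb K(A_J)$.

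For $v\in[0,1]^\Sigma$, let $J(v)=\{\sigma:v_\sigma=0\}$. Put
$$E=\{v\in[0,1)^\Sigma:J(v)\ne\emptyset\}\cong\mathbb R^q,$$
$$\mathcal B=\{f\in C_0(E,D):f(v)\in A_{J(v)}\text{ for all }v\}.$$
The algebra $\mathcal B$ is the iterated mapping cone of the cube. Since $\mathbb K$ takes mapping cones to homotopy fibres, $\mathbb K(\mathcal B)$ is the total fibre of the cube $\mathbb K(A_J)$. As $A_\emptyset=0$, this total fibre is $\Omega^q\operatorname{hocolim}_{J\ne\emptyset}\mathbb K(A_J)$.

Compare with the cube having $D$ at every nonempty $J$. This identifies the first map of (4), up to sign, with
$$K_1(\mathcal B)\longrightarrow K_1(C_0(E,D))\cong K_0(D).$$

Let $\operatorname{ch}_q=c_q\operatorname{tr}(g^{-1}dg)^q$ be the odd Chern character form on the complex general linear group. It has rational periods and integrates to $1$ on the Bott generator. For a piecewise smooth $u:E\to GL_n(D)$ equal to $1$ outside a compact set, the trace of its class in $K_0(D)$ is
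$$\pm c_q\int_E\operatorname{Tr}(u^{-1}du)^q.\tag{5}$$
Indeed, (5) is additive and homotopy invariant, and it has the correct value on the product of the Bott generator with a projection.

Represent a class of $K_1(\mathcal B)$ by an invertible $u\in1+M_n(\mathcal B)$. For $v$ near $v_0$ we have $J(v)\subset J(v_0)$, and hence $A_{J(v_0)}\subset A_{J(v)}$. Using a partition of unity, we may therefore approximate $u$ and assume
$$u(v)=1+\sum_i h_i(v)a_i.$$
Here $a_i\in M_n(A_{J_i})$ has smooth transform in the coordinates of Step 2. The function $h_i$ is smooth and compactly supported in $\{v\in[0,1)^\Sigma:J(v)\subset J_i\}$.

For $J\neq\emptyset$, define
$$Q_J=\{v\in[0,1]^\Sigma:v_\sigma=0\text{ for }\sigma\in J\},\qquad \mathcal Y_J=Q_J\times\bar Z_J.$$
The transform of $u$ gives smooth maps $\hat u_J:\mathcal Y_J\to GL_{n|V|}(\mathbb C)$. They equal $1$ on the faces $v_\sigma=1$. They are also *compatible*: for $J\subset J'$, the restriction of $\hat u_J$ to $Q_{J'}\times\bar Z_J$ is the pullback of $\hat u_{J'}$.

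Let $\Omega^*$ be the complex of compatible families $\omega=(\omega_J)$ of smooth complex forms on the $\mathcal Y_J$ that pull back to zero on the faces $v_\sigma=1$. Orient the facets $Q_{\{\sigma\}}$ as part of the boundary of the cube. For $\omega\in\Omega^q$, define
$$\mu(\omega)=\sum_{\sigma\in\Sigma}\int_{\bar Z_{\{\sigma\}}}\Big(\int_{Q_{\{\sigma\}}\times\{z\}}\omega_{\{\sigma\}}\Big)\,dz.$$
By (1), the number (5) equals $\pm\mu(\hat u^*\operatorname{ch}_q)$.

### Step 6. The current $\mu$ is a rational cycle

The functional $\mu$ vanishes on exact forms. To see this, apply Stokes' theorem to each inner integral. A face $Q_{\{\sigma,\tau\}}$ occurs twice, with opposite orientations. The two contributions cancel because the maps from $\bar Z_{\{\sigma\}}$ and $\bar Z_{\{\tau\}}$ to $\bar Z_{\{\sigma,\tau\}}$ preserve measure.

Let $\Omega^*_{\mathbb Q}\subset\Omega^*$ consist of the forms in $dv,dp,dt$ whose coefficients, on each component, are rational polynomials in $v$ and $p$. By (2), the restriction maps preserve this condition. The integral of a rational polynomial over a rational polytope is rational, so
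$$\mu(\Omega^q_{\mathbb Q})\subset\mathbb Q.$$

Call a singular simplex in $\mathcal Y_J$ *rational* if it lifts to an affine simplex with rational vertices in the coordinates $(v,p,t)$. Let $C_*$ be the chain complex over $\mathbb Q$ generated by these simplices, subject to two relations. Simplices in a face $v_\sigma=1$ are zero, and a simplex in $Q_{J'}\times\bar Z_J$ equals its image in $\mathcal Y_{J'}$.

We claim that inclusion and integration give isomorphisms
$$H^*(\Omega_{\mathbb Q})\otimes\mathbb C\cong H^*(\Omega),\qquad H^*(\Omega_{\mathbb Q})\cong\operatorname{Hom}(H_*(C),\mathbb Q).\tag{6}$$
Filter all three complexes by $\dim Q_J$. Compatible forms on $\partial Q_J\times\bar Z_J$ extend to $\mathcal Y_J$ by linear interpolation, one cube coordinate at a time. This procedure preserves rational polynomial forms. So the graded pieces are the corresponding complexes of the pairs
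$$(Q_J,\partial Q_J)\times\bar Z_J.$$
Each component of $\bar Z_J$ is a convex polytope times a torus. For these pairs, (6) follows from the Poincaré lemma and the fact that constant forms represent the cohomology of a torus. The five lemma proves (6), and shows that the groups are finite-dimensional.

By (6), there is a rational cycle $c\in C_q$ such that $\mu(\omega)=\int_c\omega$ for every closed $\omega\in\Omega^q$. The chain $\hat u_*c$ is a rational smooth singular cycle of the pair $(GL_{n|V|}(\mathbb C),1)$. Therefore
$$\mu(\hat u^*\operatorname{ch}_q)=\int_{\hat u_*c}\operatorname{ch}_q\in\mathbb Q.$$
Thus (4) takes rational values, and Proposition 3.1 is proved. ∎

## 4. From nilpotent structures to decompositions

Let $U$ be a manifold with a map to $B\pi$ and a nilpotent structure. By the *image* of a connected space over $U$ we mean the image of its fundamental group in $\pi$.

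Call the structure *essential* if every orbit has infinite image. In that case, delete from each $U_\alpha$ the components over which the fibres of $p_\alpha$ have finite image. The remaining sets still cover $U$ and form a nilpotent structure. So in this section we assume that every fibre of every $p_\alpha$ has infinite image.

About the frame bundle we use only that it is a principal $SO(n)$-bundle with $n\ge3$. In particular, this section applies to the pullback to $N\times\mathbb R$ of an essential structure on $N$.

For a nonempty finite set $I$ of indices, put $U_I=\bigcap_{\alpha\in I}U_\alpha$.

**Lemma 4.1.** *There are smooth $SO(n)$-equivariant fibre bundles $q_I:FU_I\to Y_I$ with compact nilmanifold fibres such that:*

1. *every fibre has infinite, virtually abelian image;*
2. *every fibre is contained in, or disjoint from, each $FU_\beta$;*
3. *if $I'\subset I$, the fibres of $q_I$ are unions of fibres of $q_{I'}$.*

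*Proof.* At a given frame, the fibres of the $p_\alpha$, $\alpha\in I$, are nested. Write the largest as $\Gamma\backslash G$. The fibres then correspond to a chain of connected rational normal subgroups $G_\alpha\subset G$.

Let $H\subset G$ be the Malcev closure of $\ker(\Gamma\to\pi)$. It is normal, and it contains no $G_\alpha$ because the fibres have infinite image. Define
$$C_\alpha=\{g\in G_\alpha:[g,G_\alpha]\subset H\},\qquad C_I=\prod_{\alpha\in I}C_\alpha.$$
The group $C_\alpha$ is the preimage of the centre of the nontrivial nilpotent group $G_\alpha/(G_\alpha\cap H)$. So $C_\alpha$ and $C_I$ are connected, rational and normal in $G$, and they are not contained in $H$.

If $G_\alpha\subset G_\beta$, then $[C_\alpha,C_\beta]\subset[G_\beta,C_\beta]\subset H$. Hence $[C_I,C_I]\subset H$. The image of $\Gamma\cap C_I$ in $\pi$ is therefore infinite and finitely generated, with finite commutator subgroup. Such a group is virtually abelian.

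Take the images of the cosets of $C_I$ as the fibres of $q_I$. The construction uses only the affine structures and the kernels of the maps to $\pi$. It is thus invariant under the structure groups and under $SO(n)$, and it defines an equivariant fibre bundle.

Property 2 holds because each new fibre lies in a fibre of some $p_\alpha$. Property 3 holds because $C_\alpha$ depends only on the fibre of $p_\alpha$. ∎

Call a set $X\subset U_I$ *$I$-saturated* if $FX$ is a union of fibres of $q_I$.

**Lemma 4.2.** *Let $X$ be path-connected and $I$-saturated. Let $\mathcal E$ be either the local system $\mathcal U\pi$ or a complex rank-one local system that is nontrivial on a fibre of $q_I$. Then $H_*(X;\mathcal E)=0$.*

*Proof.* Let $\Gamma$ be the fundamental group of a fibre, and let $\Gamma_0$ be the kernel of its action on $\mathcal E$. Some central element $\gamma\in\Gamma/\Gamma_0$ acts with $\gamma-1$ invertible. This is clear in rank one. For $\mathcal U\pi$, take a central element of infinite order in the infinite finitely generated nilpotent group $\Gamma/\Gamma_0$.

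Central elements act trivially on group homology, so $H_*(\Gamma/\Gamma_0;\mathcal E)=0$. The nilpotent group $\Gamma$ acts unipotently on the finite-dimensional space $H_*(\Gamma_0;\mathbb C)$. The Hochschild–Serre spectral sequence then gives $H_*(\Gamma;\mathcal E)=0$. The Serre spectral sequence of $q_I$ gives $H_*(FX;\mathcal E)=0$.

Finally, the spectral sequence of $FX\to X$ has second page $H_*(X;\mathcal E)\otimes H_*(SO(n);\mathbb C)$. A lowest nonzero group $H_j(X;\mathcal E)$ would survive in it. So there is none. ∎

**Lemma 4.3.** *Every compact set $C\subset U$ is covered by the interiors of finitely many compact connected smooth domains $B_j=\{f_j\le r_j\}\subset U_{I_j}$, $1\le j\le e$, with these properties:*

1. *$f_j$ is smooth on an $I_j$-saturated neighbourhood of $B_j$, and its lift is constant on the fibres of $q_{I_j}$;*
2. *$B_j$ has virtually abelian image;*
3. *if $i<j$ and $B_i\cap B_j\ne\emptyset$, then $I_j\subset I_i$.*

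*All of this persists when the $r_j$ are slightly decreased.*

*Proof.* Put $I(x)=\{\alpha:x\in U_\alpha\}$. Let $O_x$ be the projection of the fibre of $q_{I(x)}$ through a frame at $x$. By Lemma 4.1(2), the function $I(\cdot)$ is constant on $O_x$.

The set $FO_x$ is the preimage of one $SO(n)$-orbit in $Y_{I(x)}$. The squared distance to that orbit, in an invariant metric, descends to a smooth function $f$ near $O_x$. For small $r>0$, call $B=\{f\le r\}$ a *tube of type $I(x)$*. These tubes form a neighbourhood basis of $O_x$.

An $SO(n)$-orbit has finite fundamental group. So the fundamental group of a fibre maps onto a finite-index subgroup of $\pi_1FB$, and hence of $\pi_1B$. Thus tubes satisfy 1 and 2.

List the finitely many values of $I(\cdot)$ on $C$ in order of nondecreasing cardinality, and treat them in turn. At the step for $I$, consider the points of $C$ with $I(x)=I$ that lie in the interior of no earlier tube. They form a compact set. Indeed, a limit point $y$ has $I(y)\subset I$, and points with strictly smaller index set are already covered.

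Around each such point $x$, choose a tube so thin that it misses every earlier tube that $O_x$ misses. Select finitely many of these tubes whose interiors cover the compact set.

If a new tube meets an earlier tube of type $I'$, then its central orbit $O_x$ meets $U_{I'}$. Hence $I'\subset I$. Numbering the tubes in the reverse order of their construction gives 3. ∎

**Proposition 4.4.** *Let $M^{4k}$ map to $B\pi$, and let an open set $U\subset M$ carry an essential nilpotent structure. Let $M_0\subset M$ be a compact smooth domain with $\partial M_0\subset U$. Choose tubes $B_1,\dots,B_e$ for $C=\partial M_0$ as in Lemma 4.3. Suppose a finite-index normal subgroup $\pi'\subset\pi$ meets the image of each tube in an abelian group.*

*After a slight decrease of the radii, $W=M_0\cup B_1\cup\dots\cup B_e$ is a compact manifold satisfying*
$$H_*(\partial W;\mathcal U\pi)=0,\qquad\operatorname{sign}_{(2)}W\in\mathbb Q.$$

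*Proof.* **The decomposition.** Add closed coordinate balls $B_{e+1},\dots,B_d$ in the interior of $M_0$ so that the interiors $B_j^\circ$ cover $M_0$. By Sard's theorem, we may decrease the radii slightly so that the hypersurfaces $\partial B_j$ are in general position. Triangulate $M$ with all the $B_j$ as subcomplexes. Then $W=\bigcup_jB_j$. Put
$$W_j=B_j\setminus\bigcup_{i<j}B_i^\circ.$$
In suitable local coordinates, these sets and the closure of $M\setminus W$ have the form
$$\{x_1\le0\},\quad\{x_1\ge0,\ x_2\le0\},\quad\dots,\quad\{x_1,\dots,x_p\ge0\}.$$
So $W$ is a manifold and the $W_j$ form a decomposition.

The set $W_J\cap\partial W$ is empty unless $J\subset\{1,\dots,e\}$. In that case it is the part outside $M_0$ of
$$X_J=\bigcap_{j\in J}\partial B_j\setminus\bigcup_{i\le e}B_i^\circ.$$
Since $X_J$ misses $\partial M_0$, this part is a union of components of $X_J$.

**Acyclicity.** Fix $j\le e$. Consider the finitely many sets
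$$X=S_1\cap\dots\cap S_e,\qquad S_i\in\{M,\ B_i,\ \partial B_i,\ M\setminus B_i^\circ\},\qquad S_j\in\{B_j,\partial B_j\}.$$
They include every $X_J$ with $j\in J$. Let $m$ be the last index with $S_m\ne M$. Call $X$ *basic* if $S_m$ is $B_m$ or $\partial B_m$.

A basic set is $I_m$-saturated. Indeed, for $i<m$, either $B_i$ misses $B_m$ or $I_m\subset I_i$. In the second case, Lemma 4.1 shows that a fibre of $q_{I_m}$ meeting $FB_i$ lies in a fibre of $q_{I_i}$. So $f_i$ is constant on it.

If a local system on $B_j$ is acyclic on all basic sets, then it is acyclic on all the sets $X$. To prove this, induct on the number of factors of the form $M\setminus B_i^\circ$. If $X$ is not basic, then $S_m=M\setminus B_m^\circ$. The three sets obtained by replacing $S_m$ with $M$, $B_m$ and $\partial B_m$ are acyclic by induction. The Mayer–Vietoris sequence shows that $X$ is acyclic.

By Lemma 4.2, this applies to $\mathcal U\pi$. So every $W_J\cap\partial W$ is $\mathcal U\pi$-acyclic. By Mayer–Vietoris again, so is $\partial W$.

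**Rationality.** Pass to the finite cover given by $\pi'$, replacing tubes, balls and fibres by the components of their preimages. The preceding arguments remain valid, and $\operatorname{sign}_{(2)}W$ is multiplied by $[\pi:\pi']$. We may therefore assume that the image $\Lambda_j$ of each $B_j$ is abelian. This gives condition (a) of Proposition 3.1.

Fix $j\le e$. For each component of each basic set in $B_j$, choose an element of infinite order in the image of one of its fibres. Let $T_j\subset\Lambda_j$ be this finite set. By Lemma 4.2 and the induction above, $W_J\cap\partial W$ is $\mathbb C_\chi$-acyclic whenever $j\in J$ and $\chi\in\widehat\Lambda_j$ is nontrivial on every element of $T_j$.

Let $\sigma$ be a component of such a $W_J$, so that $\Lambda_\sigma\subset\Lambda_j$. For each $\gamma\in T_j$ with a positive power in $\Lambda_\sigma$, put one such power into $T_\sigma$. Suppose $\chi_0\in\widehat\Lambda_\sigma$ is nontrivial on every element of $T_\sigma$.

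Almost every extension $\chi$ of $\chi_0$ to $\Lambda_j$ is then nontrivial on every $\gamma\in T_j$. This is automatic if $\gamma$ has a positive power in $\Lambda_\sigma$. Otherwise $\chi(\gamma)$ is uniformly distributed on the circle. Hence $\sigma\cap\partial W$ is $\mathbb C_{\chi_0}$-acyclic. The remaining strata miss $\partial W$. This proves (b), and Proposition 3.1 applies. ∎

## 5. Proofs of the theorems

**Lemma 5.1.** *Given finitely many finitely generated virtually abelian subgroups of a residually finite group $\pi$, some finite-index normal subgroup $\pi'\subset\pi$ meets each of them in an abelian group.*

*Proof.* It suffices to treat one subgroup $\Lambda$. Let $\Lambda_0\subset\Lambda$ be abelian, normal and of finite index, and let $C$ be its centralizer in $\Lambda$. By Schur's theorem, $[C,C]$ is finite.

For each nontrivial coset $gC$, choose $a\in\Lambda_0$ with $gag^{-1}a^{-1}\ne1$. This commutator is unchanged when $g$ varies in its coset. Choose $\pi'$ to miss these commutators and all nontrivial elements of $[C,C]$. By normality, $\pi'$ misses every nontrivial coset $gC$. So $\pi'\cap\Lambda$ lies in $C$ and has trivial commutator subgroup. ∎

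**Lemma 5.2.** *Let $M^n$ have bounded covering geometry, and suppose the torsion elements of $\pi=\pi_1M$ have order at most $t$. There is $\epsilon(n,t)>0$ such that, wherever $\operatorname{inj}_x<\epsilon$, the orbit through $x$ of the structure in (Q3) has infinite image.*

*Proof.* Take $\epsilon<\min(\delta/2,\,1/(20t))$. There is a geodesic loop at $x$ of length less than $2\epsilon$. Its class $\gamma$ is nontrivial because the universal cover has injectivity radius at least $1$.

If $\gamma$ had finite order, the $\langle\gamma\rangle$-orbit of a lift of $x$ would lie in a ball of radius $1/10$. Its centre of mass would be fixed by $\gamma$, which is impossible for a nontrivial deck transformation. So $\gamma$ has infinite order. By (Q3), a positive power of $\gamma$ is conjugate into the image of the orbit. ∎

We will use one further observation. Suppose $W\subset M^{4k}$ is a compact domain and $H_{2k}(W;\mathcal U\pi)\to H_{2k}(M;\mathcal U\pi)$ is onto. Then the two intersection forms agree after dividing by their radicals. Hence *all such domains have the same $L^2$-signature.*

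**Proof of Theorem C.** Apply Lemma 4.3 to $C=N\times\{0\}$ in $N\times(-1,1)$. Choose $\pi'$ for the images of the tubes by Lemma 5.1.

Embed $\pi$ in a countable acyclic group $\pi^{\rm ac}$ [BDH], and then diagonally in
$$\Pi=\pi^{\rm ac}\times(\pi/\pi').$$
The space $B\Pi$ is rationally acyclic, so $\Omega^{SO}_{4k-1}(B\Pi)\otimes\mathbb Q=0$. Hence, for some $r>0$, the disjoint union $rN$ bounds a compact manifold $M_0$ over $B\Pi$.

Put $M=M_0\cup(rN\times[0,1))$, and place the chosen tubes in a bicollar of each copy of $N$. The finite-index normal subgroup $\pi^{\rm ac}\times1$ of $\Pi$ meets their images in abelian groups. Proposition 4.4 gives a compact domain $W\supset M_0$ with rational $L^2$-signature.

Since $M$ deformation retracts to $M_0$, the observation above gives $\operatorname{sign}_{(2)}M_0=\operatorname{sign}_{(2)}W$. By (Q1),
$$\rho(N)=\frac1r\big(\operatorname{sign}_{(2)}M_0-\operatorname{sign}M_0\big)\in\mathbb Q.\qquad∎$$

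**Proof of Theorem A.** When $|\sec|\le1$, a point with injectivity radius at least $\epsilon$ is the centre of an $\epsilon$-ball of definite volume. So for large $i$, the injectivity radius of $g_i$ is everywhere less than the constant of Lemma 5.2. The associated nilpotent structure is therefore essential. By (Q2) and Theorem C,
$$\lim_i\eta(N,g_i)=\rho(N)\in\mathbb Q.\qquad∎$$

**Proof of Theorem B.** Since the volume is finite, the injectivity radius tends to zero at infinity. Let $U$ be the union of those components of the charts in (Q3) over which the fibres have infinite image. It carries an essential nilpotent structure, and $M\setminus U$ is compact by Lemma 5.2.

Each finite intersection of these charts is $\mathcal U\pi$-acyclic by Lemma 4.2. Mayer–Vietoris and a direct limit give $H_*(U;\mathcal U\pi)=0$.

Choose a compact smooth domain $M_0$ whose interior contains $M\setminus U$. By Lemma 5.1 and Proposition 4.4, there is a compact domain $W\supset M_0$ with rational $L^2$-signature and $\mathcal U\pi$-acyclic boundary.

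Let $W'$ be the closure of $M\setminus W$. Mayer–Vietoris gives
$$H_*(W;\mathcal U\pi)\oplus H_*(W';\mathcal U\pi)\cong H_*(M;\mathcal U\pi).$$
The second summand maps through $H_*(U;\mathcal U\pi)=0$. So the homology of $W$ maps onto that of $M$.

The same then holds for every domain $M_j\supset W$ in the exhaustion of (Q2). These domains all have the same $L^2$-signature as $W$. Therefore
$$\int_ML=\lim_j\operatorname{sign}_{(2)}M_j=\operatorname{sign}_{(2)}W\in\mathbb Q.\qquad∎$$
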